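\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{question}{Question}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sat}{\operatorname{sat}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Unknotting clean Lagrangian intersections\\ in dimensions four and higher}
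\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $K$ be a knotted $(n-2)$-sphere in $\R^n$ with conormal bundle $L_K$. For $n\geq 5$, we show that some compactly supported Hamiltonian image of $L_K$ meets the zero section cleanly along the unknot if and only if all Alexander modules of $K$ vanish. The same holds for ribbon knots when $n=4$. In particular, Hamiltonian isotopies can change the knot type of a clean intersection for every $n\geq 4$. The key point is a Whitney trick for Lagrangian double points of equal action. It can be performed near a $3$-dimensional set, and a second Lagrangian submanifold avoids such a set when $n\geq 4$.
\end{abstract}

\section{Introduction}

\noindent
\textbf{Background.}
A \textit{knot} in $\R^n$ is a submanifold $K$ diffeomorphic to $S^{n-2}$. Its conormal bundle $L_K\subset T^*\R^n$ is Lagrangian, and $K$ is the clean intersection of $L_K$ with the zero section $\R^n$. Suppose that we move $L_K$ by an element of the group $\Ham_c(T^*\R^n)$ of compactly supported Hamiltonian diffeomorphisms, and that the result again meets $\R^n$ cleanly along a knot. For $n=3$, Okamoto \cite{O1} asked whether the knot type can change. In \cite[Question 1.1]{O2} he singled out the following case, which we state for all $n$.

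\begin{question}\label{Q}
Let $K$ be a non-trivial knot in $\R^n$. Can $\varphi(L_K)\cap\R^n$ be a clean intersection along the unknot for some $\varphi\in\Ham_c(T^*\R^n)$?
\end{question}

The known results concern $n=3$, and they all point towards rigidity. The unknot cannot become knotted \cite{GP,O1}. The answer to Question \ref{Q} is negative when $K$ has a non-trivial $(2,q)$-torus knot or the figure-eight knot as a summand \cite{O2}. Asano--Okamoto \cite{AO} proved that the group of $K$ always surjects onto the group of the new knot, and that $(2,q)$-torus knots and the figure-eight knot keep their type. They also remark that no example of a change of knot type is known to them.

The problem is the conormal version of a question of Smith \cite[Question 1.5]{GP}, who asked whether a nearby Hamiltonian isotopy can change the knot along which two Lagrangian $3$-spheres meet. When that knot is trivial in both spheres, the answer is negative by Asplund--Li \cite{AL}, following \cite{GP,SW}.

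\

\noindent
\textbf{Main results.}
We show that rigidity fails for every $n\geq 4$, and we answer Question \ref{Q} completely for $n\geq 5$. Put $S^n=\R^n\cup\{\infty\}$. The \textit{Alexander modules} of $K$ are the homology groups, in positive degrees, of the infinite cyclic cover of $S^n\setminus K$.

\begin{thm}\label{thm-1}
Let $K$ be a knot in $\R^n$ with $n\geq 5$, or a ribbon knot in $\R^4$. The following are equivalent.
\begin{enumerate}
\item[(1)] There is $\varphi\in\Ham_c(T^*\R^n)$ such that $\varphi(L_K)$ meets $\R^n$ cleanly along the unknot.
\item[(2)] All Alexander modules of $K$ vanish.
\end{enumerate}
\end{thm}

For example, start with a non-trivial classical knot of Alexander polynomial $1$, such as the Conway knot, and spin it $n-3$ times. Spinning preserves the knot group and condition (2), and spun knots in $\R^4$ are ribbon. So for every $n\geq 4$, infinitely many non-trivial knots satisfy (1). The analogue of Smith's question therefore has a positive answer in these dimensions, even for nearby isotopies.

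\begin{cor}\label{cor-Smith}
Let $S_0,S_1$ be Lagrangian $n$-spheres in a symplectic manifold which meet cleanly along an $(n-2)$-sphere $K$. Suppose that $K\subset S_0$ is a knot as in Theorem \ref{thm-1} whose Alexander modules vanish. Then there is a Hamiltonian diffeomorphism $\varphi$, supported in any given neighborhood of $S_0$, such that $S_0\cap\varphi(S_1)$ is clean and is the unknot in $S_0$.
\end{cor}

For $n\geq 5$, the implication (2)$\Rightarrow$(1) is a case of a more general statement: Hamiltonian isotopies realize Quillen's plus construction on the complement.

\begin{thm}\label{thm-2}
Let $n\geq 5$ and let $K\subset\R^n$ be a closed submanifold of codimension $2$. Let $P$ be a perfect subgroup of $\pi_1(S^n\setminus K)$ which is the normal closure of finitely many elements. Then there is $\varphi\in\Ham_c(T^*\R^n)$ such that $\varphi(L_K)$ meets $\R^n$ cleanly along a submanifold $K'\cong K$, and $S^n\setminus K'$ is homotopy equivalent to the plus construction on $S^n\setminus K$ with respect to $P$. In particular,
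\[\pi_1(S^n\setminus K')\cong\pi_1(S^n\setminus K)/P.\]
\end{thm}

Here is the idea of the construction. We keep $L_K$ fixed and modify the zero section. The plus construction consists of surgeries along circles and $2$-spheres in $\R^n\setminus K$. These cancel in $\R^n$, though not in $\R^n\setminus K$. We perform them on the zero section, away from $L_K$, at the cost of one double point for each surgery. Since the surgeries cancel in $\R^n$, the double points can be removed so as to give a Hamiltonian image of the zero section. The difficulty is to remove them without touching $L_K$.

We first degenerate the immersion so that all its double points have the same action. The cancellation then takes place arbitrarily close to a family of segments parametrized by some Whitney disks. An algebraic condition lets us move $L_K$ off the endpoints of these segments. The rest of the family has dimension $3$, so general position applies because $n+3<2n$.

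The immersions we use are given by a standard generating function, and they are instances of Legendrian ambient surgery \cite{DR}. A Whitney trick for Lagrangian double points of equal action is due to Eliashberg--Murphy \cite{EM}. It requires a loose Legendrian end, while our argument uses no $h$-principle. The implication (1)$\Rightarrow$(2) follows the method of \cite{AO}, which is based on Li's cobordism functor \cite{Li}.

\begin{rem}
We do not settle Question \ref{Q} for $n=3$, where the general position argument fails. Theorem \ref{thm-1} does show that a negative answer for all classical knots cannot come from an argument valid in every dimension. For knots in $\R^4$ which are not ribbon, we prove only (1)$\Rightarrow$(2).
\end{rem}

\noindent
\textbf{Organization of paper.}
In Section \ref{sec-cancel}, we prove the cancellation result (Proposition \ref{prop-cancel}) and prepare the tools for checking its hypotheses. In Section \ref{subsec-general}, we deduce a topological criterion for changing a clean intersection (Theorem \ref{thm-criterion}). It is applied for $n\geq 5$ in Section \ref{subsec-high} and for $n=4$ in Section \ref{subsec-four}. The implication (1)$\Rightarrow$(2) is proved in Appendix \ref{sec-sheaf}, and the constructions do not depend on it.

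\

\noindent
\textbf{Convention.}
Throughout, $n\geq 4$ and manifolds are smooth. For closed submanifolds $K,K'\subset\R^n$, we write $K\rightsquigarrow K'$ if $\varphi(L_K)$ meets $\R^n$ cleanly along a submanifold isotopic to $K'$ for some $\varphi\in\Ham_c(T^*\R^n)$. This depends only on the isotopy classes of $K$ and $K'$. Orientation-preserving diffeomorphisms of $\R^n$ are isotopic to the identity. Hence a closed submanifold of an oriented manifold diffeomorphic to $\R^n$ determines an isotopy class in $\R^n$.

\section{Cancellation of Lagrangian double points}\label{sec-cancel}

\subsection{Preliminaries}

Let $(x,s)$ be the coordinates of $\R^n=\R^{n-1}\times\R$, with dual coordinates $(\xi,\sigma)$. Let $V$ be a second copy of $\R^{n-1}\times\R$, with coordinates $v=(x,z)$ and dual coordinates $(\xi,\eta)$. We use the symplectomorphism
\[\Theta\colon T^*\R^n\to T^*V\colon (x,s;\xi,\sigma)\mapsto(x,\ \sigma+1-s^2;\ \xi,\ -s).\]

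\begin{defi}
A function $u\colon V\to\R$ is \textit{admissible} if $u-z$ has compact support and $1$ is a regular value of $u$. It is \textit{trivial} if it is joined to $z$ by a smooth path of functions without critical points, all equal to $z$ outside a fixed compact set.
\end{defi}

For an admissible $u$, we define
\[Q_u=\{(v,s)\in V\times\R\mid u(v)+s^2=1\},\qquad \iota_u\colon Q_u\to T^*V\colon (v,s)\mapsto(v,-s\,du_v).\]
The map $\iota_u$ is a proper immersion. It is exact Lagrangian, since the Liouville form pulls back to $-s\,du=2s^2ds$. It identifies $(v,s)$ with $(v,-s)$ when $v$ is a critical point of $u$, and it has no other double points. The image $\iota_z(Q_z)$ is $\Theta(\R^n)$. When $Q_u$ is connected, we orient it by the coordinates $(x,s)$ at infinity.

Suppose that admissible functions $u$ and $u'$ agree outside a compact subset of $\{u<1\}\cap\{u'<1\}$. Then there is a unique diffeomorphism $Q_u\to Q_{u'}$ which preserves $v$ and the sign of $s$. We call it the \textit{sheetwise diffeomorphism}.

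\begin{lem}\label{lem-trivial}
If $u$ is trivial, then $\iota_u(Q_u)=\Psi(\Theta(\R^n))$ for some $\Psi\in\Ham_c(T^*V)$.
\end{lem}
\begin{proof}
The path from $z$ to $u$ gives an isotopy of proper Lagrangian embeddings of $\R^n$ which is constant outside a compact set. Since $H^1_c(\R^n;\R)=0$, it is generated by a compactly supported Hamiltonian.
\end{proof}

\subsection{Application to clean Lagrangian intersections}

We say that a closed submanifold $K\subset\R^n$ is \textit{adapted} to an admissible function $u$ if there are a submanifold $J\subset\R^{n-1}$ and $T>0$ such that:
\begin{itemize}
\item $K\cap\{|s|\leq T\}=J\times[-T,T]$.
\item $J\times(-\infty,1]\subset V$ is disjoint from $\supp(u-z)$.
\item $|\eta|<T$ at every point of $\iota_u(Q_u)\cup\iota_z(Q_z)$ over $\supp(u-z)$.
\end{itemize}
In this case, the points of $\Theta(L_K)$ with $|\eta|<T$ lie over $J\times(-\infty,1]$. So $\Theta(L_K)$ meets neither $\iota_u(Q_u)$ nor $\iota_z(Q_z)$ over $\supp(u-z)$. Elsewhere these two sets coincide. Therefore $\Theta(L_K)$ meets $\iota_u(Q_u)$ cleanly, away from the double points, along the image of
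\[K_u=\{((x,1-s^2),s)\mid (x,s)\in K\}\subset Q_u.\]

\begin{prop}\label{prop-cancel}
Let $K$ be adapted to $u$, and let $D$ be the critical set of $u$. Suppose that there is a compact set $Z$ with $D\subset Z\subset u^{-1}(0)$ satisfying the following conditions.
\begin{enumerate}
\item[(a)] $Z\setminus D$ is a $2$-dimensional submanifold of $V$.
\item[(b)] An isotopy of $Q_u$ with compact support in $Q_u\setminus(D\times\{\pm1\})$ moves $K_u$ off $Z\times\{\pm1\}$.
\item[(c)] For every $\epsilon>0$, there is a trivial function $u'$, equal to $u$ outside the $\epsilon$-neighborhood of $Z$, such that $|u'-u|<\epsilon$ and $du'_v$ is within $\epsilon$ of the segment $[0,1]\cdot du_v$ for all $v$.
\end{enumerate}
Then $Q_u\cong\R^n$ and $K\rightsquigarrow K_u$.
\end{prop}
\begin{proof}
Put $S=\iota_u(Q_u)$. The isotopy in (b) is supported in the embedded part of $S$. Cutting off its cotangent lift in a Weinstein neighborhood, we extend it to a compactly supported Hamiltonian isotopy of $T^*V$ which preserves $S$. Let $L$ be the resulting image of $\Theta(L_K)$. Then $L$ meets $S$ cleanly along $\iota_u(K')$, where $K'$ is isotopic to $K_u$ and disjoint from $Z\times\{\pm1\}$.

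Consider the compact set
\[\widehat Z=\{(v,r\,du_v)\mid v\in Z,\ |r|\leq 1\}.\]
It meets $S$ in $\iota_u(Z\times\{\pm1\})$, which is disjoint from $L$. So $L\cap\widehat Z$ is a compact subset of
\[\widehat Z\setminus S=\{(v,r\,du_v)\mid v\in Z\setminus D,\ |r|<1\},\]
and this is a $3$-manifold by (a). Choose finitely many Hamiltonians with compact support in $T^*V\setminus S$ whose vector fields span the tangent spaces of $T^*V$ near $L\cap\widehat Z$. Since $n+3<2n$, Sard's theorem shows that the time-one map of a small generic linear combination moves $L$ off $\widehat Z$. We obtain $\Psi'\in\Ham_c(T^*V)$ such that $L'=\Psi'(\Theta(L_K))$ is disjoint from $\widehat Z$ and meets $S$ cleanly along $\iota_u(K')$.

Now take $u'$ as in (c). Over the closed $\epsilon$-neighborhood of $Z$, both $S$ and $\iota_{u'}(Q_{u'})$ lie in a neighborhood of $\widehat Z$ which shrinks to $\widehat Z$ as $\epsilon\to0$. So for small $\epsilon$, these two pieces are disjoint from the closed set $L'$. Over the rest of $V$, the sets $S$ and $\iota_{u'}(Q_{u'})$ coincide. Hence $L'$ meets $\iota_{u'}(Q_{u'})$ cleanly along $\iota_{u'}(K')$, and the sheetwise diffeomorphism identifies $(Q_u,K')$ with $(Q_{u'},K')$.

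Let $\Psi$ be given by Lemma \ref{lem-trivial} for $u'$. Then $\varphi=\Theta^{-1}\Psi^{-1}\Psi'\Theta$ belongs to $\Ham_c(T^*\R^n)$ and $\varphi(L_K)$ meets $\R^n$ cleanly. The pair $(\R^n,\varphi(L_K)\cap\R^n)$ is orientation-preservingly diffeomorphic to $(Q_u,K_u)$.
\end{proof}

\subsection{Moving a submanifold off disks}

This subsection provides the tool for checking condition (b). Polyhedra are compact subcomplexes of a smooth triangulation of the ambient manifold. We use the following standard fact, which is proved one elementary collapse at a time (compare \cite{H}).
\begin{itemize}
\item[$(*)$] Suppose that a polyhedron $X$ collapses onto $X_0$. Given neighborhoods $O$ of $X_0$ and $O'$ of $X\setminus X_0$, an ambient isotopy with compact support in $O'\setminus X_0$ moves $X$ into $O$.
\end{itemize}

\begin{lem}\label{lem-surface}
Let $Y$ be a manifold of dimension $n\geq5$ and let $K$ be a closed submanifold of codimension $2$ in its interior. Suppose that a properly embedded compact surface $\Delta\subset Y$ is homotopic, relative to its boundary, to a map $g$ into $Y\setminus K$. Then $\Delta$ is isotopic, relative to its boundary, to a surface in $Y\setminus K$ which is homotopic to $g$ in $Y\setminus K$.
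\end{lem}
\begin{proof}
We may assume that $g$ is an embedding. A generic homotopy is an isotopy if $n\geq6$. If $n=5$, it is an isotopy except for finitely many crossing changes. Each of these can be reversed in an arbitrarily small neighborhood of an arc joining two sheets of the surface. Carry these arcs along, disjointly, to the end of the homotopy, and make them disjoint from $K$ by general position. Reversing all the crossing changes there gives the required surface.
\end{proof}

For $n=4$, we use the light bulb theorem for disks instead.

\begin{thm}[Gabai, Theorem 0.6(i) of \cite{G}]\label{thm-Gabai}
Let $Y$ be a compact simply connected $4$-manifold. Let $\Delta,\Delta'$ be properly embedded disks which agree near their boundary, and suppose that an embedded $2$-sphere in $\partial Y$ meets $\partial\Delta$ transversely in one point. If $\Delta$ and $\Delta'$ are homotopic relative to the boundary, then they are isotopic relative to the boundary.
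\end{thm}

\begin{lem}\label{lem-disk}
Let $K\subset\R^n$ be a closed submanifold of codimension $2$ and let $D\subset\R^n\setminus K$ be a polyhedron. Let $W$ be a finite union of disjoint smooth $2$-disks, possibly with corners, such that $D\cup W$ is a polyhedron and $W\cap D=\partial W$. Suppose that $D$ collapses onto a graph $\Gamma\supset\partial W$, and that each component of $\partial W$ is null-homotopic in $\R^n\setminus K$. Then an isotopy with compact support in $\R^n\setminus D$ moves $K$ off $W$.
\end{lem}
\begin{proof}
Once $K$ has been moved off one disk, we add this disk to $D$. The new $D$ collapses onto a graph containing the remaining boundary circles. So we may assume that $W$ is a single disk.

We may also assume that $D=\Gamma$. Indeed, suppose that $\psi_t$ has compact support in $\R^n\setminus\Gamma$ and moves $K$ off $W$. By $(*)$, there is a diffeomorphism $e$ which fixes $K\cup W$ and moves $D$ off the support of $\psi_t$. Then $e^{-1}\psi_te$ is as required.

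Let $Y$ be a large ball minus a thin open regular neighborhood of $\Gamma$, and put $\Delta=W\cap Y$. By general position, $Y$ is simply connected and $\partial\Delta$ bounds a singular disk $\Delta'$ in $Y\setminus K$. By isotopy extension, it suffices to move $\Delta$ off $K$ by an isotopy in $Y$ relative to the boundary. If $n\geq5$, then $Y$ is $2$-connected and Lemma \ref{lem-surface} applies.

Let $n=4$. Choose a maximal forest in $\Gamma$ containing all edges of $\partial W$ but one. The meridian spheres of the edges outside this forest lie in $\partial Y$ and form a basis of $\pi_2(Y)=H_2(Y)$. One of them, say $G$, meets $\partial\Delta$ once, and the others miss $\partial\Delta$.

Take $\Delta'$ to be a generic immersion which agrees with $\Delta$ near the boundary. Remove its double points by tubing into parallel copies of $G$ (the Norman trick, see \cite{FQ}). Each removal changes the homotopy class by $\pm[G]$, according to the sign of the double point. We can first create local double points of either sign, so the coefficient of $[G]$ can be prescribed. The other coefficients can be prescribed by tubing into copies of the other basis spheres. All of this takes place in $Y\setminus K$. We obtain an embedded disk in $Y\setminus K$ which is homotopic to $\Delta$ in $Y$ relative to the boundary. Theorem \ref{thm-Gabai} completes the proof.
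\end{proof}

\subsection{A model function}\label{subsec-model}

Fix $k\geq1$ and integers $m_{ij}\geq0$ for $1\leq i,j\leq k$. From these data, we construct functions which satisfy conditions (a) and (c).

\subsubsection{A Morse function and a gradient-like vector field}

Choose disjoint closed disks $E_1,\dots,E_k\subset\R^{n-1}$. In the interior of each $E_i\times[-1,1]$, modify the pair $(z,\partial_z)$ by the standard birth of two critical points, of indices $2$ and $3$ and with values $-\frac12$ and $\frac12$. We obtain a Morse function $f\colon V\to\R$ with $\{|f|<1\}=\{|z|<1\}$, and a gradient-like vector field $\zeta^0$.

Put $\Sigma=f^{-1}(0)$. Then $\Sigma_i=\Sigma\cap(E_i\times\R)$ is a copy of $S^2\times S^{n-3}$ minus an open ball. Its factors are the descending sphere $a^0_i\cong S^2$ of the index $3$ point and the ascending sphere $b_i\cong S^{n-3}$ of the index $2$ point. We omit the index $i$ to denote unions.

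Choose disjoint arcs in $\Sigma$, with $m_{ij}$ of them running from $a^0_i$ to $b_j$. We require that such an arc leaves $\Sigma_i$ and enters $\Sigma_j$ along lines of the collars $\Sigma_l\setminus(a^0_l\cup b_l)$, and otherwise avoids $\bigcup_l\Sigma_l$. Let $\Sigma^*$ be $\bigcup_l\Sigma_l$ with a thin $1$-handle attached along each arc. It is a regular neighborhood of the union of $a^0$, $b$ and the arcs.

Inside $\Sigma^*$, push $a^0$ through $b$ by a finger move along each arc, and call the result $a=\bigcup_ia_i$. Each move creates two intersection points and a Whitney disk at the tip of the finger. Let $W$ be the union of these disjoint disks. The manifold $\Sigma^*$ collapses onto the union of $a^0\cup b$ and the solid fingers. Each solid finger is a $3$-ball, and it collapses from its base onto the rest of its boundary together with its Whitney disk. Therefore
\begin{equation}\label{collapse}
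\Sigma^*\text{ collapses onto }a\cup b\cup W.
\end{equation}

Alter $\zeta^0$ just above the interior of $\Sigma^*$ to obtain a gradient-like field $\zeta$ for $f$ whose descending spheres in $\Sigma$ are the $a_i$ (see \cite[Lemma 4.7]{M}). Let $D_a\subset\{f\geq0\}$ be the union of the descending disks bounded by the $a_i$. Let $D_b\subset\{f\leq0\}$ be the union of the ascending disks bounded by the $b_j$. We put
\[D=D_a\cup D_b,\qquad Z=D\cup W.\]
In each sphere $a_i$ or $b_j$, choose a tree containing all points of $a\cap b$ and all arcs of $\partial W$ on that sphere. A disk collapses onto any tree in its boundary. Hence
\begin{equation}\label{graph}
W\cap D=\partial W,\text{ and $D$ collapses onto a graph containing }\partial W.
\end{equation}

The orbits of $\zeta$ through $\Sigma\setminus(a\cup b)$ run from $f=-\infty$ to $f=+\infty$. For $a\cup b\subset X\subset\Sigma$, let $\sat(X)$ be the complement in $V$ of the orbits through $\Sigma\setminus X$. A smooth function on $\Sigma$ which equals $1$ near $a\cup b$ extends to a smooth $\zeta$-invariant function on $V$ which equals $1$ on $\sat(a\cup b)$. We denote the extension by the same letter.

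\subsubsection{Making the critical values equal}

\begin{lem}\label{lem-flat}
Let $O\subset\Sigma^*$ be an open neighborhood of $a\cup b$ in $\Sigma$. There is an admissible function $u$ such that:
\begin{itemize}
\item $u=f$ outside a compact subset of $\sat(O)\cap\{|f|<1\}$, and $\{|u|<1\}=\{|f|<1\}$.
\item $u^{-1}(0)=\Sigma\cup D$, $du=0$ on $D$, and $\zeta u>0$ on $V\setminus D$.
\end{itemize}
\end{lem}
\begin{proof}
For each $v\in V\setminus D$, there is a smooth function $w_v$ which vanishes on $\Sigma$ and near $D$, and which satisfies $fw_v\geq0$, $\zeta w_v\geq0$ and $(\zeta w_v)(v)>0$. We take $w_v=g\cdot h(f)$, where $g$ is a $\zeta$-invariant bump function on a thin tube of orbits around $v$ and $h$ is chosen as follows. If $f(v)=0$, put $h(r)=r$. If $f(v)>0$, the forward orbit of $v$ goes to infinity because $v\notin D_a$. We then take $h$ non-decreasing, with $h'(f(v))>0$, and zero below a level slightly less than $f(v)$. The case $f(v)<0$ is symmetric.

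Sum countably many $w_v$ with sufficiently small positive coefficients. This gives a smooth function $w$ such that $fw\geq0$, $w=0$ on $\Sigma\cup D$, $dw=0$ on $D$, and $\zeta w>0$ off $D$.

Let $\kappa\colon\Sigma\to[0,1]$ have compact support in $O$ and equal $1$ near $a\cup b$. Let $\theta\colon\R\to\R$ vanish on $[-\frac23,\frac23]$, have positive derivative elsewhere, and be the identity outside $[-\frac34,\frac34]$. Put $f_\kappa=(1-\kappa)f+\kappa\,\theta(f)$. This function vanishes on the compact neighborhood $H=\{\kappa=1,\ |f|\leq\frac23\}$ of $D$. We have $\zeta f_\kappa\geq0$ everywhere, with strict inequality outside $H$.

Take $\chi\geq0$ equal to $1$ near $H$, with compact support in $\sat(O)\cap\{|f|<1\}$. On $\supp d\chi$, the function $\zeta f_\kappa$ has a positive lower bound. Hence $u=f_\kappa+c\chi w$ has the required properties for small $c>0$.
\end{proof}

\begin{lem}\label{lem-c}
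The function $u$ and the set $Z$ satisfy conditions (a) and (c) of Proposition \ref{prop-cancel}.
\end{lem}
\begin{proof}
Condition (a) holds since $Z\setminus D$ is the interior of $W$. For (c), we start from the trivial function $z$. It agrees with $u$ outside a compact subset of $\sat(\Sigma^*)\cap\{|u|<1\}$, and we will shrink this subset towards $Z$.

Let $X$ range over the compact neighborhoods of $a\cup b\cup W$ in $\Sigma$, and let $\delta$ range over $(0,1)$. The sets $\sat(X)\cap\{|u|\leq\delta\}$ are compact and their intersection is $Z$. Fix $X$ so that this set lies in the $\epsilon$-neighborhood of $Z$ for all small $\delta$. Fix $\rho\colon\Sigma\to[0,1]$ supported in $X$ and equal to $1$ near $a\cup b\cup W$.

By (\ref{collapse}) and $(*)$, a compactly supported isotopy of $\Sigma\setminus(a\cup b)$ moves $\Sigma^*$ into $\{\rho=1\}$. Extend it to an isotopy $G_t$ of $V$ which preserves $u$, maps orbits to orbits, and is the identity near $\sat(a\cup b)$. The functions $z\circ G_t^{-1}$ have no critical points and agree with $u$ outside a fixed compact set. So $u_1=z\circ G_1^{-1}$ is trivial. It equals $u$ outside a compact subset of $\{\rho=1,\ |u|<1,\ |u_1|<1\}$.

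Put $\delta'=\delta^2/4$. Take a compactly supported isotopy $h_t$ of $\R$, fixed near $0$, with $h_1([-1,1])\subset(-\delta',\delta')$. Since $\zeta u>0$ where $u\neq0$, it lifts to an isotopy $H_t$ of $V$ along the orbits of $\zeta$ with $u\circ H_t=h_t\circ u$. As before, $u_2=h_1\circ u_1\circ H_1^{-1}$ is trivial. It equals $u$ outside a compact set
\[E\subset\{\rho=1,\ |u|<\delta',\ |u_2|<\delta'\}.\]
The set $E$ contains $D$, because $u_2$ has no critical points.

For any $\delta''\in(0,1)$, there is a diffeomorphism $\vartheta$ of $\R$ supported in $[-\delta,\delta]$ such that $0<\vartheta'\leq1+\delta$ and $\vartheta(r)=\delta''r$ for $|r|\leq\delta'$. For $t\in[0,1]$, put
\[u'_t=u_2+t\rho\cdot(\vartheta(u_2)-u_2).\]
On $E$ we have $d\rho=0$, so $du'_t=(1-t+t\delta'')\,du_2\neq0$. Outside $E$ we have
\[du'_t=\bigl(1-t\rho+t\rho\,\vartheta'(u)\bigr)\,du+t\,(\vartheta(u)-u)\,d\rho,\]
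which is positive on $\zeta$ because $\zeta\rho=0$. So $u'=u'_1$ is trivial.

The function $u'$ equals $u$ outside $\sat(X)\cap\{|u|\leq\delta\}$, and $|u'-u|\leq2\delta$. Outside $E$, the last formula shows that $du'$ is within $C\delta$ of $[0,1]\cdot du$, where $C$ depends only on $u$ and $\rho$. On $E$, we have $du'=\delta''du_2$. Choosing first $\delta$ and then $\delta''$ small, we obtain (c).
\end{proof}

\section{Proof of main results}\label{sec-proof}

The implication (1)$\Rightarrow$(2) of Theorem \ref{thm-1} is the next proposition, which is proved in Appendix \ref{sec-sheaf}.

\begin{prop}\label{prop-necessary}
Let $K$ be a knot in $\R^n$, $n\geq4$, and let $U$ be the unknot. If $K\rightsquigarrow U$, then all Alexander modules of $K$ vanish.
\end{prop}

\subsection{General case}\label{subsec-general}

Let $N$ be the connected sum of $\R^n$ with $k$ copies of $S^2\times S^{n-2}$. Let $A^0_i=S^2\times\mathrm{pt}$ and $B_i=\mathrm{pt}\times S^{n-2}$ be the factors of the $i$-th copy. The triple $(N,A^0,B)$ is characterized by three properties:
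\begin{itemize}
\item $A^0$ and $B$ each consist of $k$ disjoint spheres with trivial normal bundles.
\item $A^0_i$ meets $B_j$ transversely in $\delta_{ij}$ points.
\item Surgery on $B$ gives $\R^n$.
\end{itemize}
Indeed, a regular neighborhood of $A^0_i\cup B_i$ is then a punctured $S^2\times S^{n-2}$. Surgery on these spheres needs no choice of framing, since $\pi_2(SO(n-2))=\pi_{n-2}(SO(2))=0$.

Let $A=\bigcup_iA_i$ be isotopic to $A^0$ in $N$ and transverse to $B$. Let $K\subset N\setminus(A\cup B)$ be a closed submanifold of codimension $2$. Surgery on either $A$ or $B$ turns $N$ into $\R^n$, so $K$ gives two submanifolds $K_A$ and $K_B$ of $\R^n$. After orienting the spheres and joining them to a base point, we have equivariant intersection numbers $A_i\cdot B_j\in\Z[\pi_1(N\setminus K)]$.

\begin{thm}\label{thm-criterion}
Suppose that $A_i\cdot B_j=\delta_{ij}$ in $\Z[\pi_1(N\setminus K)]$, and that $\pi_1(N\setminus(K\cup A))\to\pi_1(N\setminus K)$ is injective. Then $K_B\rightsquigarrow K_A$.
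\end{thm}

The second hypothesis is automatic for $n\geq5$. For the proof, we first put the pair $(A,B)$ in a normal form. Parts (1) and (2) of the next lemma are the usual arguments with finger moves, as in \cite{FQ}.

\begin{lem}\label{lem-normal}
Call $(A,B)$ \emph{standard of type $(m_{ij})$} if it is ambient isotopic to a pair obtained from $(A^0,B)$ by $m_{ij}$ finger moves of $A^0_i$ through $B_j$, along disjoint arcs.
\begin{enumerate}
\item[(1)] Two standard pairs of the same type are ambient isotopic.
\item[(2)] Every pair $(A,B)$ as above becomes standard after finitely many finger moves.
\item[(3)] For a standard pair, any sign-preserving permutations of the sets $A_i\cap B_j$ are induced by an orientation-preserving diffeomorphism of $N$ which preserves each $A_i$ and each $B_j$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The space $N\setminus(A^0\cup B)$ is $\R^n$ minus $k$ points, so it is simply connected. Hence two systems of arcs of the same type are homotopic, and they are isotopic since $n\geq4$. A finger move is determined by its arc together with a field of oriented $2$-planes normal to the arc. This field starts at the tangent plane of $A^0$, and it ends at a plane not tangent to $B$. The space of such fields is connected, because the oriented Grassmannian of $2$-planes in $\R^{n-1}$ is simply connected and the allowed final planes form a connected set.

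(2) A finger move on a standard pair gives a standard pair, since the new arc can be moved off the old fingers. A generic isotopy from $A^0$ to $A$ consists of ambient isotopies of the pair, finger moves, and their inverses. So let $A^+$ be obtained from $A^-$ by one finger move. If (2) holds for $A^+$, it clearly holds for $A^-$. If it holds for $A^-$, it holds for $A^+$, because the arcs can be made disjoint and finger moves along disjoint arcs commute. The claim follows by induction.

(3) By (1), we may assume that $A_i\cap B_j$ lies in a chart $\C\times\C\times\R^{n-4}$ which meets no other sphere, and in which
\[B_j=\C\times0\times\R^{n-4},\qquad A_i=\operatorname{graph}(g)\times0\]
for a map $g\colon\C\to\C$ with non-degenerate zeros. To see this, start from the identity map if $i=j$ and from the constant map $1$ if $i\neq j$, and create pairs of zeros. Each such birth is a finger move. The charts for different $(i,j)$ can be taken disjoint.

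Given a sign-preserving permutation of the zeros, choose a compactly supported isotopy $\psi_t$ of $\C$ such that $\psi_1^{-1}$ induces this permutation and $g\circ\psi_1=g$ near the zeros. Then $(g\circ\psi_1)/g$ is smooth, nowhere zero, and equal to $1$ outside a compact set. So it equals $e^{h}$ for a compactly supported function $h$. The path $g\circ\psi_t$, followed by the path $e^{(1-t)h}g$, is a loop of maps with non-degenerate zeros. Extend the resulting loop of transverse pairs to an ambient isotopy. Its final map is the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-criterion}]
\textit{Step 1: identification with the model.}
Finger moves can be performed away from $K$, and they change neither the hypotheses nor $K_A$ and $K_B$. So we may assume that $(A,B)$ is standard, of type $(m_{ij})$. Take the model of Section \ref{subsec-model} for these numbers, and consider the Morse function
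\[F\colon V\times\R\to\R\colon(v,s)\mapsto f(v)+s^2.\]
Let $\chi_0\geq0$ be any compactly supported function on $V$ which equals $1$ near the critical points of $f$. Then $\widetilde\zeta=\zeta+\chi_0(v)\,s\,\partial_s$ is gradient-like for $F$. The critical points of $F$ have indices $2$ and $3$. Their descending manifolds are those of $\zeta$ times $\{0\}$, and their ascending manifolds are those of $\zeta$ times $\R$.

The coordinates $(x,s)$ identify $F^{-1}(-1)$ with $\R^n$, and we have $F^{-1}(1)=Q_f$. In $F^{-1}(0)$, the descending spheres are $a\times0$ and the ascending spheres are $(D_b\times\R)\cap F^{-1}(0)$. With $\zeta^0$ in place of $\zeta$, these spheres have the three properties characterizing $(N,A^0,B)$. Moreover, $a\times0$ is obtained from $a^0\times0$ by finger moves of type $(m_{ij})$. By Lemma \ref{lem-normal}(1), we may therefore identify
\[N=F^{-1}(0),\qquad A=a\times0,\qquad B=(D_b\times\R)\cap N.\]

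Since $A_i\cdot B_j=\delta_{ij}$, the points of $A_i\cap B_j$, except for one point if $i=j$, can be arranged in pairs with opposite signs and equal group elements. We replace $K$ by its image under a diffeomorphism from Lemma \ref{lem-normal}(3), so that these become the pairs joined by the disks of $W$. As the spheres are simply connected, we obtain:
\begin{equation}\label{null}
\text{each component of $\partial W\times0$ is null-homotopic in }N\setminus K.
\end{equation}

\textit{Step 2: making $K_B$ adapted.}
Make $K$ transverse to $\Sigma\times0=N\cap\{s=0\}$. Choose the neighborhood $O$ in Lemma \ref{lem-flat} so that $\overline O\times0$ misses $K$, and let $u$ be the function given by that lemma. Take $\chi_0$ supported in $\sat(O)$.

The orbits of $\widetilde\zeta$ through $K$ form a cylinder $\mathcal C\subset F^{-1}([-1,1])$. Its lower end is $K_B\subset\R^n$ and its upper end is $K_A\subset Q_f$. The lower end meets $\{s=0\}$ transversely in a submanifold $J\subset\R^{n-1}$. The $\zeta$-orbits through $J\times\{-1\}$ avoid $\sat(\overline O)$, so they reach every level of $f$.

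For $(x,z)$ near $J\times[-1,1]$, let $\phi(x,z)$ be the point with $f=z$ on the $\zeta$-orbit of $(x,-1)$. This is an embedding of a collar, and it is the inclusion near $z=-1$. By the uniqueness of collars, it extends to a diffeomorphism $\phi$ of $V$ which is isotopic to the identity with compact support in $\{z>-1\}$. We pull back all our data by $\phi$ and keep the same notation. Conditions (a) and (c) are unaffected. Near $J\times(-\infty,1]$, we now have $u=f=z$ and $\chi_0=0$, and $\zeta$ is a positive multiple of $\partial_z$.

Next we stretch $K_B$ in the $s$-direction, keeping $K_B\cap\{s=0\}=J$, until it equals $J\times[-T,T]$ in $\{|s|\leq T\}$. All descending manifolds lie in $\{s=0\}$, so this corresponds to an isotopy of $K$ in $N\setminus(A\cup B)$. For large $T$, the submanifold $K_B$ is adapted to $u$, and the orbits forming $\mathcal C$ are segments parallel to the $z$-axis. Hence the sheetwise diffeomorphism identifies $(Q_u,(K_B)_u)$ with $(Q_f,K_A)$. In particular, $Q_u\cong\R^n$.

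\textit{Step 3: condition (b).}
Put $X=F^{-1}([0,1])\setminus\mathcal C$. Up to homotopy, $X$ is obtained from $N\setminus K$ by attaching $3$-cells. The flow identifies $N\setminus(K\cup A)$ with the complement in $Q_f\setminus K_A$ of spheres of codimension $3$. So the second hypothesis says that $\pi_1(Q_f\setminus K_A)\to\pi_1(X)$ is injective.

The projection of $\mathcal C$ to $V$ misses $\supp(u-z)$, which contains $D$. Hence $\partial W\times[-1,1]$ lies in $X$. By (\ref{null}), the circles $\partial W\times\{\pm1\}$ are null-homotopic in $X$, and therefore in $Q_f\setminus K_A$. The sheetwise diffeomorphism fixes these circles, so they are null-homotopic in $Q_u\setminus(K_B)_u$.

By (\ref{graph}), Lemma \ref{lem-disk} applies to $D\times\{\pm1\}$ and $W\times\{\pm1\}$ in $Q_u$, and it gives condition (b). Conditions (a) and (c) hold by Lemma \ref{lem-c}. Proposition \ref{prop-cancel} now shows that $K_B\rightsquigarrow K_A$.
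\end{proof}

\subsection{Proof of Theorems \ref{thm-1} and \ref{thm-2} for $n\geq5$}\label{subsec-high}

The surgeries below are those of the plus construction for manifolds, which goes back to Kervaire \cite{K}.

\begin{proof}[Proof of Theorem \ref{thm-2}]
Put $G=\pi_1(\R^n\setminus K)$ and $\pi=G/P$. Represent normal generators of $P$ by disjoint circles $\gamma_1,\dots,\gamma_k$ in $\R^n\setminus K$. They bound disjoint disks in $\R^n$. Surgery on them, with the framings given by these disks, produces $(N,A^0,B)$, where $B$ is the union of the belt spheres. We have $K\subset N\setminus B$, $K_B=K$ and $\pi_1(N\setminus K)=\pi$.

Let $\widetilde M$ be the universal cover of $N\setminus K$, and let $\widetilde B$ be the preimage of $B$. Since $N\setminus(K\cup B)\cong\R^n\setminus(K\cup\bigcup_i\gamma_i)$ has fundamental group $G$, we have $\pi_1(\widetilde M\setminus\widetilde B)=P$. Consider the exact sequence
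\[\pi_2(N\setminus K)=H_2(\widetilde M)\to H_2(\widetilde M,\widetilde M\setminus\widetilde B)\cong\Z[\pi]^k\to H_1(\widetilde M\setminus\widetilde B)=P/[P,P]=0.\]
The first map is given by the equivariant intersection numbers with the $B_j$. So there are $\alpha_i\in\pi_2(N\setminus K)$ with $\alpha_i\cdot B_j=\delta_{ij}$.

For $n\geq5$, an element of $\pi_2(N)\cong\Z^k$ is determined by its intersection numbers with the $B_j$. Hence $\alpha_i$ is homotopic to $A^0_i$ in $N$. By Lemma \ref{lem-surface}, $A^0$ is isotopic to a system $A\subset N\setminus K$ representing the $\alpha_i$. Theorem \ref{thm-criterion} gives $K\rightsquigarrow K_A$.

The traces of the two surgeries form a cobordism $X$ from $S^n\setminus K$ to $S^n\setminus K_A$ with $\pi_1(X)=\pi$. It is built on $S^n\setminus K$ from $2$-handles and $3$-handles, and their boundary matrix over $\Z[\pi]$ is the identity. Thus $X$ is the plus construction with respect to $P$. Dually, $X$ is built on $S^n\setminus K_A$ from handles of indices $n-2\geq3$ and $n-1$, with invertible boundary matrix. By Whitehead's theorem, $S^n\setminus K_A\to X$ is a homotopy equivalence.
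\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1} for $n\geq5$]
By Proposition \ref{prop-necessary}, it remains to prove (2)$\Rightarrow$(1). Let $P$ be the commutator subgroup of $\pi_1(S^n\setminus K)$. It is the normal closure of finitely many elements, and it is perfect because the first Alexander module vanishes. Let $K'$ be given by Theorem \ref{thm-2}. Then $\pi_1(S^n\setminus K')\cong\Z$, and the universal cover of $S^n\setminus K'$ is acyclic by (2). So $S^n\setminus K'$ is homotopy equivalent to a circle. A knot with this property is the unknot, by Levine \cite{Le} for $n\geq6$ and Shaneson \cite{Sh} for $n=5$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-1} for ribbon knots in $\R^4$}\label{subsec-four}

The unknotting theorem is not available in dimension $4$, so we construct the unknot directly. The argument is close in spirit to Lickorish's construction of knotted contractible $4$-manifolds \cite{Lic}.

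Let $Y$ be the connected sum of $\R^4$ with $k$ copies of $S^1\times S^3$, and let $U\subset Y$ be an unknot in the summand $\R^4$. The group $\pi_1(Y\setminus U)$ is free on a meridian $t$ and the core circles $x_i=S^1\times\mathrm{pt}$.

A ribbon knot $K\subset\R^4$ is the double of a ribbon disk. We may assume that this disk has $k+1$ minima and that its $i$-th band joins the $0$-th minimum to the $i$-th. Take the product of the usual handle decomposition of the disk exterior \cite[Section 6.2]{GS} with an interval. This shows that $(\R^4,K)$ is obtained from $(Y,U)$ by surgery on framed circles
\[r_i=x_i\,w_i\,t^{-1}w_i^{-1}\in\pi_1(Y\setminus U),\qquad i=1,\dots,k,\]
for some words $w_i$. By sliding the summands $S^1\times S^3$ around $U$, we make $g_i=x_it^{-1}$ the core circles. As words in $t,g_1,\dots,g_k$, the $r_i$ satisfy:
\begin{equation}\label{words}
\text{$r_i$ has exponent sum $0$ in $t$, and it becomes $g_i$ on setting $t=1$.}
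\end{equation}

Consider the infinite cyclic cover of $Y\setminus U$ defined by the exponent sum in $t$. Its first homology is the free $\Z[t^{\pm1}]$-module on the $[g_j]$. Write $[r_i]=\sum_jR_{ij}[g_j]$. The matrix $R$ presents the first Alexander module of $K$, and $R|_{t=1}=I$.

\begin{lem}\label{lem-matrix}
If the first Alexander module of $K$ vanishes, this description can be chosen so that (\ref{words}) holds and $R=I$.
\end{lem}
\begin{proof}
The following moves do not change the result of the surgery: adding a summand $S^1\times S^3$ with $r_{k+1}=g_{k+1}$, replacing $r_i$ by $t^mr_i^{\pm1}t^{-m}$, and the handle slides $r_i\mapsto r_i\,t^mr_j^{\pm1}t^{-m}$ for $j\neq i$.

By hypothesis, $R$ is invertible. Since $K_1(\Z[t^{\pm1}])=\{\pm t^m\}$ by \cite{BHS}, after adding summands we can reduce $R$ to $I$ by moves of the last two kinds. These moves multiply $R$ on the left by $R^{-1}$. Now apply their inverses in the reverse order, with every $m$ replaced by $0$. This restores (\ref{words}). It multiplies the matrix on the left by $R|_{t=1}=I$, so the matrix remains $I$.
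\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-1} for $n=4$]
Assume (2), and take the $r_i$ as in Lemma \ref{lem-matrix}, disjoint from the core circles $g_j$. Homotopic systems of circles in a $4$-manifold are isotopic. So by (\ref{words}), there are disjoint annuli in $Y$ joining $r_i$ to $g_i$. They may meet $U$. We transport the framing of $r_i$ to $g_i$ along the annulus.

Let $N$ be obtained from $Y$ by surgery on all the $r_i$ and $g_i$. Let $B_i$ and $B'_i$ be the belt spheres for $g_i$ and $r_i$ respectively. The $i$-th annulus, capped off by the two surgery disks, is a sphere $A^0_i$ with trivial normal bundle. It meets each of $B_j$ and $B'_j$ in $\delta_{ij}$ points. Surgery on $B$ turns $(N,U)$ into $(\R^4,K)$. So $(N,A^0,B)$ is the triple of Section \ref{subsec-general}, and $U_B=K$.

Surgery on the $g_i$ alone turns $(Y,U)$ into $(\R^4,U)$. In this $\R^4$, the circle $r_i$ bounds a disk $W_i$, which consists of the annulus and the surgery disk for $g_i$. By (\ref{words}), $r_i$ is null-homotopic in $\R^4\setminus U$. Apply Lemma \ref{lem-disk} with $D=\bigcup_ir_i$, and invert the isotopy. This moves the $W_i$, relative to a neighborhood of their boundaries, to disks $W'_i$ disjoint from $U$. Capping off the $W'_i$, we obtain a system $A\subset N\setminus U$ which is isotopic to $A^0$.

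The sphere $A_i$ meets $B'_j$ in $\delta_{ij}$ points, and $A\cup B'$ misses $U$. Hence surgery on $A$ has the same effect on $(N,U)$ as surgery on $B'$. So $U_A$ is the unknot. The spheres $B'_i$ also show that the meridians of $A$ are null-homotopic in $N\setminus(U\cup A)$. Therefore
\[\pi_1(N\setminus(U\cup A))\cong\pi_1(N\setminus U)=\langle t\rangle.\]

Finally, remove from $W'_i$ small disks around its intersection points with $B$. The rest lies in $Y\setminus U$ and lifts to the infinite cyclic cover. The meridian of $B_j$ is $g_j$, so this lift gives the relation $[r_i]=\sum_j(A_i\cdot B_j)[g_j]$. Thus $A_i\cdot B_j=R_{ij}=\delta_{ij}$. By Theorem \ref{thm-criterion}, we have $K=U_B\rightsquigarrow U_A$, which is (1). The converse is Proposition \ref{prop-necessary}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Smith}]
Identify a neighborhood of $S_0$ with a disk bundle in $T^*S_0$. By \cite[Lemma 2.3]{O1}, after a Hamiltonian isotopy supported near $K$, the sphere $S_1$ agrees with $L_K$ in a smaller disk bundle. Conjugate the diffeomorphism of Theorem \ref{thm-1} by a scaling of the fibers so that it is supported in this smaller bundle, and extend it by the identity.
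\end{proof}

\appendix

\section{Proof of Proposition \ref{prop-necessary}}\label{sec-sheaf}

We work in $T^*S^n$ and take $K$ and $U$ real analytic. Suppose that $L=\varphi(L_K)$ meets the zero section cleanly along $U$. By \cite[Lemma 2.3]{O1}, we may assume that $L=L_U$ near the zero section. Then $C=L\setminus U$ is an exact Lagrangian cobordism from the unit conormal bundle $\Lambda_U$ to $\Lambda_K$. It has no points over a neighborhood of $\infty\in S^n$.

Fix a field $\bfk$. Let $\Sh_\Lambda$ be the dg category of complexes of sheaves on $S^n$ with perfect stalks, whose microsupport lies in the union of the zero section and the cone over $\Lambda$. Let $\Loc$ denote complexes with locally constant cohomology and perfect stalks. Since $L\cong S^{n-2}\times\R^2$ is simply connected and spin, it carries Maslov data, which we restrict to $C$ and to its ends. We obtain microlocalization functors $\mu\colon\Sh_\Lambda\to\Loc(\Lambda)$ for $\Lambda=\Lambda_U,\Lambda_K$. The Maslov data extend over $L_U$ and $L_K$, so $\mu(\bfk_U)$ and $\mu(\bfk_K)$ are shifts of the constant local system. We normalize the grading so that $\mu(\bfk_U)=\bfk_{\Lambda_U}$.

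By \cite[Theorem 1.1]{Li}, there is a fully faithful functor
\[\Phi\colon\Sh_{\Lambda_U}\times_{\Loc(\Lambda_U)}\Loc(C)\to\Sh_{\Lambda_K}.\]
It glues a pair $(\mathcal F,\mathcal L)$ to a microsheaf on $S^n\cup L$, and then applies the specialization of Nadler--Shende \cite{NS} along the Liouville flow. Specialization changes nothing where the family of supports is constant. This is the case along the positive end and over a neighborhood of $\infty$. Hence
\begin{equation}\label{compatible}
\mu(\Phi(\mathcal F,\mathcal L))\cong\mathcal L|_{\Lambda_K},\qquad \Phi(\mathcal F,\mathcal L)_\infty\cong\mathcal F_\infty.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop-necessary}]
We first show that $[U]$ generates $H_{n-2}(L;\Z)$. By (\ref{compatible}), the sheaf $\Phi(\bfk_{S^n},0)$ is locally constant of rank one, so it is $\bfk_{S^n}$. Likewise, $\Phi(\bfk_U,\bfk_C)$ vanishes outside $K$ and has microlocal rank one, so it is a shift of $\bfk_K$.

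Now $\Hom^*(\bfk_{S^n},\bfk_K)$ is free of rank one over $\Hom^*(\bfk_K,\bfk_K)$. In the source of $\Phi$, the corresponding ring is $H^*(L;\bfk)$ by the Mayer--Vietoris sequence. It acts by restriction on the corresponding module $H^*(U;\bfk)$. So $H^*(L;\bfk)\to H^*(U;\bfk)$ is an isomorphism for every field $\bfk$, and the claim follows. Consequently, $H_1(C;\Z)\cong\Z$ is generated by the fiber circle of $\Lambda_U$, and also by that of $\Lambda_K$. We orient the meridians of $U$ and $K$ so that these two generators agree.

Let $\alpha\in\bfk\setminus\{0,1\}$. Write $\bfk_\alpha$ for the rank one local system with monodromy $\alpha$ on $C$, on $S^n\setminus U$ or on $S^n\setminus K$. Let $j^U$ and $j^K$ be the inclusions of the two complements into $S^n$. Up to a shift, $\mu(j^U_!\bfk_\alpha)$ has rank one and monodromy $\alpha$. So the pair $(j^U_!\bfk_\alpha,\bfk_\alpha[m])$ defines an object of the source of $\Phi$ for some $m\in\Z$. Let $\mathcal F$ be its image.

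By (\ref{compatible}), the restriction of $\mathcal F$ to $S^n\setminus K$ is $\bfk_\beta$ for some $\beta\in\bfk^*$. Apply $\mu$ to the exact triangle
\[j^K_!\bfk_\beta\to\mathcal F\to\mathcal F_K\to .\]
The first two terms become shifted rank one local systems, with monodromies $\beta$ and $\alpha$. The third has constant cohomology sheaves, because $K$ is simply connected. Since $\alpha\neq1$, the long exact sequence of cohomology sheaves forces $\beta=\alpha$ and $\mu(\mathcal F_K)=0$. Thus $\mathcal F_K=0$ and $\mathcal F\cong j^K_!\bfk_\alpha$. By full faithfulness,
\[H^*_c(S^n\setminus K;\bfk_\alpha)\cong\Hom^*(\bfk_{S^n},\mathcal F)\cong\Hom^*(\bfk_{S^n},j^U_!\bfk_\alpha)\cong H^*_c(S^n\setminus U;\bfk_\alpha)=0.\]
By Poincar\'e duality, $H_*(S^n\setminus K;\bfk_\alpha)=0$.

Let $\gamma$ be a meridian of $K$. We conclude that $H_*(S^n\setminus K,\gamma;\bfk_\alpha)=0$ for every field $\bfk$ and every $\alpha\in\bfk^*$, the case $\alpha=1$ being Alexander duality. The chain complex of the infinite cyclic cover of $(S^n\setminus K,\gamma)$ is equivalent to a finite free complex over $\Z[t^{\pm1}]$. We have shown that it is acyclic modulo every maximal ideal, so it is acyclic by Nakayama's lemma. The preimage of $\gamma$ is a line. Hence all Alexander modules of $K$ vanish.
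\end{proof}

\end{document}
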